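\documentclass[letterpaper,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\allowdisplaybreaks[2]
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}\newcommand{\T}{\mathbb T}\newcommand{\E}{\mathbb E}
\newcommand{\e}{\varepsilon}\newcommand{\al}{\alpha}\newcommand{\be}{\beta}
\newcommand{\g}{\gamma}\newcommand{\ld}{\lambda}\newcommand{\pa}{\partial}
\newcommand{\les}{\lesssim}\newcommand{\ges}{\gtrsim}\newcommand{\ft}{\widehat}
\newcommand{\jb}[1]{\langle #1\rangle}\newcommand{\scr}{s_{\rm crit}}
\newcommand{\cB}{\mathcal B}\newcommand{\cC}{\mathcal C}\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}\newcommand{\cL}{\mathcal L}\newcommand{\cO}{\mathcal O}
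\newcommand{\cP}{\mathcal P}\newcommand{\cR}{\mathcal R}\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}\newcommand{\cX}{\mathcal X}\newcommand{\cY}{\mathcal Y}
\newcommand{\Per}{\operatorname{Per}}

\begin{document}

\title[Blowup for defocusing cubic fractional NLS]
{Finite time blowup for the defocusing cubic fractional NLS on the real line and on the circle}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that smooth solutions of the one-dimensional defocusing equation $i\pa_tu-|D|^\be u=|u|^2u$ can blow up in finite time. This holds on $\R$ and on $\T$, for all $\be$ in an interval to the right of the root $\be_*\approx0.194$ of $1-2\be=\be^\be(1-\be)^{1-\be}$. The blowup is self-similar. Its profile is a small solitary wave which emits an exponentially small wave backwards and is driven to infinite frequency by the recoil. As a consequence, smooth data that are arbitrarily small in $H^s(\R)$, for any $s$ below the scaling critical regularity, can blow up in an arbitrarily short time.
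\end{abstract}

\maketitle

\section{Introduction}

We study the defocusing cubic fractional nonlinear Schr\"odinger equation (NLS)
\begin{equation}\label{NLS}
\begin{cases}i\pa_tu-|D|^\be u=|u|^2u\\ u(0)=u_0,\end{cases}
\qquad x\in\R\ \text{ or }\ x\in\T,
\end{equation}
where $D=-i\pa_x$ and $0<\be<1$. Equations of this type go back to the work of Majda, McLaughlin, and Tabak \cite{MMT} on wave turbulence. The flow conserves the mass $\int|u|^2$, the momentum $\int\bar u\,Du$, and the positive energy
\[\int\tfrac12\big||D|^{\be/2}u\big|^2+\tfrac14|u|^4\,dx.\]
On $\R$, the scaling $u\mapsto\ell^{\be/2}u(\ell^\be t,\ell x)$ preserves the $\dot H^{\scr}$-norm, where $\scr=\frac{1-\be}2$. Thus \eqref{NLS} is energy-supercritical when $\be<\frac12$. Since $H^n$, $n\ge1$, is an algebra, data in $H^\infty$ generate a unique local smooth solution, which can be continued as long as it stays bounded in $L^\infty$.

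\subsection{Ill-posedness and global regularity}
Choffrut and Pocovnicu \cite{CP} proved norm inflation for \eqref{NLS} in $H^s(\R)$, $s<0$. On $\T$, Oh and Wang \cite{OW} also treated $0<s<\scr$. These results say that smooth solutions can become large quickly. They leave open whether a smooth solution can cease to exist.

In the positive direction, Thirouin \cite{Th} proved global regularity on $\T$ for $\frac23<\be<1$. Ionescu and Pusateri \cite{IP} proved it on $\R$ for small localized data when $\be=\frac12$. For the half-wave equation ($\be=1$), the defocusing flow is global, and Chen \cite{Chen} recently constructed solutions whose Sobolev norms grow in infinite time. Finite time blowup occurs for the focusing half-wave equation \cite{KLR}.

Blowup for a scalar defocusing NLS was discovered by Merle, Rapha\"el, Rodnianski, and Szeftel \cite{MRRS} in dimensions $d\ge5$, after an example of Tao \cite{Tao} for systems. Recent constructions cover dimensions three to five \cite{BCGS} and give stable blowup on $\T^{12}$ \cite{OA}. See \cite{CIP,SWZ} for real-valued wave equations. All these examples are in several space dimensions. We know of no earlier example for a defocusing NLS with a power nonlinearity in dimension one.

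\subsection{Finite time blowup}
The function $\log(1-2\be)-\be\log\be-(1-\be)\log(1-\be)$ is strictly concave on $(0,\frac12)$ and tends to $0$ at $0$. It is positive at $\frac16$ and negative at $\frac15$. Hence
\begin{equation}\label{bstar}
1-2\be=\be^\be(1-\be)^{1-\be}
\end{equation}
has a unique root $\be_*$ in $(0,\frac12)$, and $\frac16<\be_*<\frac15$.

\begin{theorem}[Blowup for defocusing fractional NLS]\label{THM}
There exists $\delta_*>0$ such that, for every $\be\in(\be_*,\be_*+\delta_*)$, there are $\g,\omega>0$ and a smooth bounded function $Q\not\equiv0$ with the following properties.

\smallskip\noindent
{\rm(i) (Self-similar solution).} For any $T$, the function
\[u_Q(t,x)=\ld^{-\frac\be2+\frac{i\omega}\g}\,Q\Big(\frac x\ld+\frac\be\g\Big),\qquad \ld=\big(\be\g(T-t)\big)^{\frac1\be},\]
solves the equation in \eqref{NLS} on $(-\infty,T)\times\R$.

\smallskip\noindent
{\rm(ii) (Blowup on $\R$).} There exist $u_0\in C_c^\infty(\R)$ and $T>0$ such that the solution $u$ of \eqref{NLS} belongs to $C([0,T);H^\infty(\R))$ and
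\[\lim_{t\uparrow T}\,(T-t)^{\frac12}\|u(t)-u_Q(t)\|_{L^\infty}=0.\]
In particular, $\|u(t)\|_{L^\infty}\sim(T-t)^{-\frac12}$ as $t\uparrow T$.

\smallskip\noindent
{\rm(iii) (Blowup on $\T$).} There exist $u_0\in C^\infty(\T)$ and $T>0$ such that the solution of \eqref{NLS} on $\T$ is smooth on $[0,T)$ and $\|u(t)\|_{L^\infty}\sim(T-t)^{-\frac12}$ as $t\uparrow T$.
\end{theorem}

Part (iii) shows that the global regularity theorem of \cite{Th} does not extend to all $\be>0$. Functions of one variable then give blowup on $\T^d$ for every $d$. Rescaling the solution in (ii) with $\ell\to\infty$ gives the following form of ill-posedness, which applies in particular to the energy space $H^{\be/2}(\R)$.

\begin{corollary}[Instantaneous blowup below scaling]
Let $\be\in(\be_*,\be_*+\delta_*)$, $s<\scr$, and $\eta>0$. There exists $u_0\in C_c^\infty(\R)$ with $\|u_0\|_{H^s}<\eta$ whose solution blows up at a time $T<\eta$.
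\end{corollary}

\subsection{Comments on the proof and further remarks}
Since $|\xi|^\be$ is concave for $\xi>0$, the envelope of a wave packet at frequency one obeys, to leading order, the \emph{focusing} cubic NLS. The defocusing equation \eqref{NLS} therefore has approximate solitary waves of small amplitude $\e$. Such a wave is resonant with a linear wave at a negative frequency $-a$, and it radiates.

Heuristically, each unit of radiated mass carries the momentum $-a$. The mass $M$ of the solitary wave decreases and its momentum $P$ increases. Along the scaling symmetry, $M\propto\ell^{\be-1}$ and $P\propto\ell^\be$. So the emission moves the wave along its scaling orbit exactly when
\begin{equation}\label{balance}
(1-\be)\,aM=\be P.
\end{equation}
As $\e\to0$, this condition becomes \eqref{bstar}.

Radiating solitary waves of \eqref{NLS}, and their drift to high frequencies, were studied formally and numerically by Zakharov, Guyenne, Pushkarev, and Dias \cite{ZGPD} and by Rumpf, Newell, and Zakharov \cite{RNZ}. The physical picture above is theirs. The same recoil is familiar in optics \cite{AK}. Our contribution is to show that it can balance the scaling exactly and produce a singularity.

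The main difficulty is that the radiation has size $e^{-c/\e}$, and we must prove that it is not zero. As in the formal theory of such tails \cite{PRG}, we work in Fourier space. There the cubic term is monotone on nonnegative functions, and we obtain matching upper and lower bounds by comparison (Lemma~\ref{LEM:tail}). A second difficulty is that the radiation has a nonlinear self-interaction over an exponentially long distance, which we resolve by a WKB construction.

The splitting of the radiation into a wave and a decaying part follows Beale \cite{Be}. Self-similar profiles bifurcating from a soliton through an exponentially small flux also appear, for the slightly mass-supercritical focusing NLS, in \cite{BMR}. The passage from a profile to compactly supported data by removing finitely many unstable directions is standard; see for example \cite{MRRS}.

\begin{remark}
The number $\delta_*$ is not computed, and we do not prove blowup for the other values of $\be<\frac12$. We make no claim about stability.
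\end{remark}

\noindent{\it Notation.}
We write $\ft f(\xi)=\int e^{-iy\xi}f\,dy$, $\jb{f,g}=\operatorname{Re}\int f\bar g$, and $\|\cdot\|_r=\|\cdot\|_{L^r}$. Operators are real-linear. Set
\[N(u)=|u|^2u,\qquad \cV_Qh=2|Q|^2h+Q^2\bar h.\]
Throughout, $\be$ is close to $\be_*$ and $\e>0$ is small. Until Lemma~\ref{LEM:smooth}, constants are uniform in both. Fix $\sigma=\frac37$, so that $\scr<\sigma<\frac{2-\be}4$. Let $\cH^n=\dot H^\sigma\cap\dot H^n$ and $\cH=\cH^1$. These spaces embed in $C_0(\R)$, contain $C_c^\infty$ densely, and satisfy
\[\|fg\|_{\cH^n}\les\|f\|_\infty\|g\|_{\cH^n}+\|g\|_\infty\|f\|_{\cH^n}.\]
We often use Hardy's inequality $\||y|^{-\sigma}f\|_2\les\|f\|_{\dot H^\sigma}$.

\smallskip\noindent{\it Organization of the paper.}
Sections~\ref{S2} and \ref{S3} construct the solitary wave and its radiation. Section~\ref{S4} inverts the linearized operator. Theorem~\ref{THM} (i) is proved in Section~\ref{S5}, and parts (ii) and (iii) in Section~\ref{S6}.

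\section{The solitary wave and its Fourier tail}\label{S2}

In this section, we construct an approximate solitary wave and determine the size of its error. Set $\kappa=\frac12\be(1-\be)$, $\omega=1-\be+\kappa\e^2$, and
\[p(\xi)=\omega+\be\xi-|\xi|^\be,\qquad \Lambda=\tfrac\be2+y\pa_y,\qquad \cL=p(D)+i\g\Lambda.\]
With $\ld$ as in Theorem~\ref{THM}, the substitution
\begin{equation}\label{ssv}
u(t,x)=\ld^{-\frac\be2+\frac{i\omega}\g}U\Big(\tau,\frac x\ld+\frac\be\g\Big),\qquad \ld=e^{-\g\tau},\qquad dt=\ld^\be d\tau,
\end{equation}
turns \eqref{NLS} into $i\pa_\tau U+\cL U=N(U)$. We therefore have to solve
\begin{equation}\label{profile}
\cL Q=N(Q).
\end{equation}

The symbol $p$ is positive on $[0,\infty)$, and $p'\ge\be$ on $(-\infty,0)$. It has a single zero $-a$. For $|\eta|\le\frac12$,
\begin{equation}\label{taylor}
p(1+\eta)=\kappa\big(\e^2+\eta^2-c_1\eta^3+O(\eta^4)\big),\qquad c_1=\tfrac{2-\be}3.
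\end{equation}
By \eqref{bstar}, $a=\be_*/(1-\be_*)$ when $(\e,\be)=(0,\be_*)$. Hence $\frac15<a<\frac14$. Put
\[\al=e^{-\frac{\pi(1+a)}{2\e}},\qquad \rho(y)=\jb{\e y},\qquad S(y)=\sqrt{2\kappa}\,\e\,e^{iy}\operatorname{sech}(\e y).\]
A bound by $\al^{c-}$ means a bound by $C_\delta\al^{c-\delta}$ for every $\delta>0$. Such bounds absorb powers of $\e^{-1}$. We write $f=\cO(\al^c)$ if every Schwartz seminorm of $f$ is $\les\al^{c-}$.

\begin{proposition}[The solitary wave]\label{PROP:Q0}
There are functions $Q_0$ and $G$, depending continuously on $\e$, whose Fourier transforms are real and supported in $\{|\xi-1|\le4\}$, such that
\begin{equation}\label{Q0eq}
p(D)Q_0-N(Q_0)=-G
\end{equation}
and the following hold.

\noindent{\rm(i)} We have $\|Q_0\|_1+\|\Lambda Q_0\|_1\les\e^{-C}$. Moreover $Q_0=Q^\flat+Q^\sharp$, where
\[Q^\flat=\cO(1),\qquad\|Q^\sharp\|_{H^1}+\|\Lambda Q^\sharp\|_{H^1}\les\al^{0.784-}.\]
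For $F\in\{Q_0,Q^\flat\}$, we have $|F-S|\les\e^2\rho^{-1}$ and $|F'|\les\e\rho^{-1}$.

\noindent{\rm(ii)} $G=\cO(\al)$, $\ft G=0$ on $\{|\xi-1|\le1.1\}$, and $\ft G(-a)\sim\|\ft G\|_\infty\sim\al$.

\noindent{\rm(iii)} The quantities $M=\|Q_0\|_2^2$ and $P=\jb{DQ_0,Q_0}$ satisfy $M\sim\e$ and
\[P/M=1+\big(\tfrac{2-\be}6+o(1)\big)\e^2.\]
\end{proposition}

We cut off the resonance. Write $\xi=1+\e k$ and $k_*=(1+a)/\e$. Let $\Theta(\xi)=\theta(k_*-|k|)$, where $\theta$ is smooth and nondecreasing, equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$. We solve
\[Q_0=(\Theta/p)(D)N(Q_0)\quad\text{and set}\quad G=(1-\Theta)(D)N(Q_0).\]
Then \eqref{Q0eq} holds. For $Q_0=\sqrt\kappa\,\e e^{iy}\int q(k)e^{i\e ky}dk$ with $q$ real, the equation reads
\begin{equation}\label{qeq}
q=\mu\,\cC(q),\qquad \mu=\frac{\kappa\e^2\Theta}p,\qquad \cC(q)(k)=\int_{k_1+k_2+k_3=k}q(k_1)q(-k_2)q(k_3).
\end{equation}
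The function $S$ corresponds to $q_0=2^{-1/2}\operatorname{sech}(\pi k/2)$, which satisfies $\cC(q_0)=(1+k^2)q_0$. We use the classical fact \cite{We} that, for $S_0=\sqrt2\operatorname{sech}x$,
\begin{equation}\label{ker}
\ker_{L^2}\big(1-\pa_x^2-\cV_{S_0}\big)=\operatorname{span}_\R\{iS_0,S_0'\}.
\end{equation}

\begin{lemma}\label{LEM:q}
Equation \eqref{qeq} has a real solution $q$, continuous in $\e$, with $\|q-q_0\|_{W^{1,1}}\les\e$.
\end{lemma}

\begin{proof}
Let $\mu_0=(1+k^2)^{-1}$. On $|\e k|\le\frac12$, \eqref{taylor} gives $\mu-\mu_0=O(\e\jb k^{-1})$ and $(\mu-\mu_0)'=O(\e\jb k^{-2})$. Elsewhere both functions have total variation $O(\e)$, because $p\ges\e$ there on the support of $\Theta$. So multiplication by $\mu-\mu_0$ has norm $O(\e)$ on the convolution algebra $W^{1,1}(\R;\R)$.

The derivative of $q-\mu_0\cC(q)$ at $q_0$ is a compact perturbation of the identity. It is injective by \eqref{ker}, since $iS_0$ and $S_0'$ have imaginary Fourier transforms. The contraction principle concludes the proof.
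\end{proof}

Set $\nu=(1+k^2)\mu$. Then
\begin{equation}\label{nu}
\log\nu=c_1\e k+O(\e+\e^2k^2)\ \text{ if }|\e k|\le\tfrac12,\qquad 0\le\nu\les\frac{k_*}{k_*-|k|}\mathbf 1_{|k|\le k_*-1}.
\end{equation}
The next lemma is the key to the nonvanishing of the radiation.

\begin{lemma}[Two-sided bounds on the tail]\label{LEM:tail}
We have $0\le q\les\nu q_0$ on $\R$, and $q\ges q_0$ for $|\e k|\le\frac12$. Moreover,
\begin{equation}\label{Cq}
\cC(q)(-k_*)\ges\e^{-2}\al,\qquad \cC(q)(k)\les\e^{-2}\al\quad\text{for }|k|\ge k_*-2.
\end{equation}
\end{lemma}

\begin{proof}
{\it Step 1: a probability measure.} For $|k|\ge1$, let $\E$ denote expectation on the plane $k_1+k_2+k_3=k$ with respect to the probability density
\[\frac{q_0(k_1)q_0(k_2)q_0(k_3)}{(1+k^2)q_0(k)}\sim k^{-2}e^{-\pi d/2},\qquad d=|k_1|+|k_2|+|k_3|-|k|.\]
Thus
\[\cC(q_0h)(k)=(1+k^2)q_0(k)\,\E[h(k_1)h(-k_2)h(k_3)].\]
By symmetry $\E k_j=k/3$. Also $\E e^d\les1$, since $\{d\le x\}$ has area $O((|k|+x)^2)$. If $I$ is the segment joining $0$ and $k$, the density of $k_j$ is
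\begin{equation}\label{marg}
\les k^{-2}\jb{k-k_j}\,e^{-\pi\operatorname{dist}(k_j,I)}.
\end{equation}
In particular, $\vartheta=\min(1,\min_j|k_j|/|k|)$ satisfies $\mathbb P(\vartheta\le x)\les x$. Comparing with a uniform variable, we get $\E e^{-x\vartheta}\le(1+cx)^{-1}$ for $x\ge0$.

\smallskip
{\it Step 2: the correction to the dispersion.} Put $\Delta=\e|k|^{1/2}+\e^2k^2$, so that $\Delta\le2$ for $|k|\le k_*$. Let
\[Z=\nu(k_1)\nu(-k_2)\nu(k_3)\,e^{\frac{c_1}2\e(k_1-k_2+k_3-k)}.\]
We claim that
\begin{equation}\label{Z}
\E Z^{3/2}\le1+C\Delta\qquad\text{for }1\le|k|\le k_*+k_*^{1/2}.
\end{equation}
Since $Z\les\e^{-3}$, we may disregard events on which $d\ges\e^{-1}$. On the event $F=\{\max_j|\e k_j|\le\frac12\}$, \eqref{nu} gives
\begin{equation}\label{logZ}
\log Z=\e L+O\big(\e+\e^2(k^2+d^2)\big),\qquad L=\tfrac{c_1}2\big(3(k_1-k_2+k_3)-k\big).
\end{equation}
Here $\E L=0$ and $|L|\les|k|+d$. If $|\e k|\le\frac14$, then $d\ge1/(4\e)$ outside $F$, and \eqref{Z} follows from Taylor's formula.

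If $|\e k|\ge\frac14$, we only need $\E Z^{3/2}\les1$. Unless $d\ge k_*/4$, at most one $|k_j|$ exceeds $2k_*/3$. By \eqref{marg}, the density of $x=k_*-|k_j|$ on $[1,k_*]$ is $\les k_*^{-2}(x+k_*^{1/2})$. Hence, by \eqref{nu},
\[\E Z^{3/2}\les1+\int_1^{k_*}\frac{x+k_*^{1/2}}{k_*^2}\Big(\frac{k_*}x\Big)^{3/2}dx\les1.\]

\smallskip
{\it Step 3: a supersolution and a subsolution.} We choose $K$ large, then $B$ large, and then $\e$ small. Let
\begin{gather*}
\psi(k)=B\e\big(1+2|k|-|k|^{1/2}\big)+B\e^2k^2\ge\tfrac78B\e,\\
q_+=\nu q_0e^{\frac{c_1}2\e k+\psi},\qquad q_-=\nu q_0e^{\frac{c_1}2\e k-\psi}\mathbf 1_{|\e k|\le1/2}.
\end{gather*}
Set $X=\sum_j\psi(k_j)-\psi(k)$. We have
\[\sum_j|k_j|^{1/2}-|k|^{1/2}\ges\vartheta|k|^{1/2},\qquad \sum_jk_j^2\le(|k|+d)^2-\tfrac23\vartheta k^2.\]
So, when $|k|$ and all $|k_j|$ are at most $k_*$,
\begin{equation}\label{X}
X\le CB\e(1+d)-cB\Delta\vartheta.
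\end{equation}
Let $K<|k|\le k_*$, so that $\e\le K^{-1/2}\Delta$. H\"older's inequality with exponents $\frac32,6,6$ gives
\[\big(\E[Ze^X]\big)^6\le\frac{(1+C\Delta)^4(1+CB\e)}{1+cB\Delta}\le1.\]
This says that $\mu\,\cC(q_+)\le q_+$ for $|k|>K$.

Now let $K<|k|\le1/(2\e)$. By \eqref{marg}, $\mathbb P(F^c)\les\e^2$. Using $e^x\ge1+x$, \eqref{logZ}, and \eqref{X}, we find
\[\E[\mathbf 1_FZe^{-X}]\ge1-C\Delta-CB\e+cB\Delta\ge1.\]
Hence $\mu\,\cC(q_-)\ge q_-$ for $|k|>K$.

\smallskip
{\it Step 4: comparison.} For $|k|\le K$, Lemma~\ref{LEM:q} gives $q=q_0(1+O_K(\e))$. So $q_-\le q\le q_+$ there once $B$ is large. For $|k|>K$, we have $\mu\les K^{-2}+\e$. The $L^1$-norms of $q$ and $q_-$ are bounded independently of $K$ and $B$.

Take $h$ to be, in this order, the positive part of $-q$, of $q-q_+$, and of $q_--q$. In each case $h$ vanishes on $[-K,K]$. Since $\cC$ is monotone on nonnegative functions, \eqref{qeq}, Step~3, and Young's inequality give
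\[\|h\|_1\le C(K^{-2}+\e)\|h\|_1.\]
Thus $h=0$, and $q_-\le q\le q_+$ everywhere. As $\psi\les1$ on $[-k_*,k_*]$, this proves the bounds on $q$.

Since $1+a<\frac32$, the triples in $[-\frac1{2\e},0]^3$ with sum $-k_*$ have area $\sim\e^{-2}$. This gives the lower bound in \eqref{Cq}. Finally, $\cC(q)\les k^2q_0(k)\E Z$. The upper bound follows from \eqref{Z} if $|k|\le k_*+k_*^{1/2}$, and from $Z\les\e^{-3}$ otherwise.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{PROP:Q0}]
Let $Q^\sharp=\chi^\sharp(D)Q_0$, where $\chi^\sharp$ is smooth, equal to $1$ for $\xi\le\frac1{100}$ and to $0$ for $\xi\ge\frac1{50}$. The pointwise bounds in (i) follow from Lemma~\ref{LEM:q} and the compact Fourier support. We next show by induction that
\begin{equation}\label{con}
\|(y\pa_y)^jQ_0\|_2+\|(y\pa_y)^jN(Q_0)\|_2\les_j\e^{-C_j}.
\end{equation}
In $(y\pa_y)^jN(Q_0)$, the terms with all $j$ vector fields on one factor are bounded by $|y||Q_0|^2|\pa_y(y\pa_y)^{j-1}Q_0|$. Since $|y||Q_0|^2\les1$, Bernstein's inequality and the induction hypothesis control these and the remaining terms. The bound for $Q_0$ then follows, because the symbols $(\xi\pa_\xi)^i(\Theta/p)$ are bounded by powers of $\e^{-1}$.

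By \eqref{con}, $Q^\flat$ and $G$ are $\cO(1)$. Lemma~\ref{LEM:tail} and $0.98/(1+a)>0.784$ give $\|Q^\sharp\|_2\les\al^{0.784}$. Interpolation with \eqref{con} then bounds $\Lambda Q^\sharp$. The symbols $\Theta/p$ and $\xi\pa_\xi(\Theta/p)$ have $H^{(1+\be)/2}$-norms $\les\e^{-C}$, so their kernels are integrable. Since $N(Q_0)$ and $\Lambda N(Q_0)$ are in $L^1$, we get the $L^1$-bounds in (i).

We have $\ft G=2\pi\kappa^{3/2}\e^2(1-\Theta)\cC(q)$. So (ii) follows from \eqref{Cq}, with $G=\cO(\al)$ obtained by interpolation.

For (iii), pair \eqref{Q0eq} with $iyQ_0$. The nonlinear term vanishes, so $\int p'\,\ft{Q_0}^2d\xi=O(\al)$. Now
\[p'(1+\eta)=2\kappa\big(\eta-\tfrac{2-\be}2\eta^2+O(|\eta|^3)\big).\]
By Lemmas~\ref{LEM:q} and \ref{LEM:tail}, $\int k^2q^2/\int q^2\to\int(S_0')^2/\int S_0^2=\frac13$, and (iii) follows.
\end{proof}

\section{The radiated wave}\label{S3}

In this section, we compute the wave emitted by the source $G$. We first do so for $\g=0$, and then continue it to distances $\g^{-1}$ and beyond.

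Let $\cP$ be $\kappa\e^2$ times the orthogonal projection onto $\operatorname{span}_\R\{iS,(\pa_y-i)S\}$. Set
\[\cB=\cV_{Q_0}+\cP,\qquad\cB^\flat=\cV_{Q^\flat}+\cP.\]
For both operators,
\begin{equation}\label{B}
\|\rho\,\cB h\|_{H^j}\les\e^2\|\rho^{-1}h\|_{H^j},\qquad j=0,1.
\end{equation}
Let $\Gamma$ denote either multiplication by $i$ or $\pa_y$. Applying $\Gamma$ to \eqref{Q0eq} gives
\begin{equation}\label{Gam}
(p(D)-\cV_{Q_0})\Gamma Q_0=-\Gamma G.
\end{equation}
Since $|Q_0-S|\les\e^2\rho^{-1}$, we also have
\begin{equation}\label{Pz}
\|\cP z\|_2\les\e^{-C}\max_\Gamma|\jb{\cP z,\Gamma Q_0}|.
\end{equation}
Fix $\chi_0\in C_c^\infty((-\frac13,-\frac16))$ equal to $1$ near $[-\frac14,-\frac15]$, and let $m=(1-\chi_0)/p$.

\begin{lemma}\label{LEM:inv}
The operators $I-m(D)\cB$ and $I-m(D)\cB^\flat$ have uniformly bounded inverses on the space $\rho L^2$ with norm $\|\rho^{-1}h\|_2$.
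\end{lemma}

\begin{proof}
By \eqref{taylor}, $m$ differs from $\kappa^{-1}(\e^2+(\xi-1)^2)^{-1}$ by $O(\e^{-1})$. Replacing $m$ by this symbol, and $Q_0$ or $Q^\flat$ by $S$, changes our operators by $O(\e)$. After modulation and scaling we obtain $I-(1-\pa_x^2)^{-1}(\cV_{S_0}+\Pi)$ on $\jb xL^2$, where $\Pi$ is the orthogonal projection onto the kernel \eqref{ker}. This is a compact perturbation of the identity. An element of its kernel lies in $H^2$, and it vanishes because $1-\pa_x^2-\cV_{S_0}$ is symmetric.
\end{proof}

Let $\chi(y)=\int_y^\infty\chi_1$, where $\chi_1$ is real with integral one, and $\ft{\chi_1}$ is smooth and supported in a sufficiently small fixed neighborhood of $0$. Put $W_0=\chi e^{-iay}$.

\begin{lemma}[The outgoing solution]\label{LEM:w}
There is a solution $w=AW_0+w_1$ of $(p(D)-\cB^\flat)w=G$, with $A\in\mathbb C$, such that
\[|A|\sim\al,\qquad \|\jb yw_1\|_{W^{1,\infty}}+\|\Lambda w_1\|_{H^1}\les\al^{1-}.\]
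Moreover,
\begin{equation}\label{flux}
\jb{G+\cV_{Q_0}w,\Gamma w}=\tfrac12\ell_\Gamma\,p'(-a)|A|^2+O(\al^{2.7}),
\end{equation}
where $\ell_\Gamma=1$ for $\Gamma=i$ and $\ell_\Gamma=-a$ for $\Gamma=\pa_y$.
\end{lemma}

\begin{proof}
Let $\cR=(p(D)+i0)^{-1}=m(D)+\cR_0$. The convolution kernel of $\cR_0$ is bounded, so $\cR_0\cB^\flat$ has norm $O(\e)$ on $\rho L^2$. By Lemma~\ref{LEM:inv}, the equation $w=\cR(G+\cB^\flat w)$ has a unique solution in $\rho L^2$, and
\[\|\cB^\flat w\|_1\les\e^{3/2}\|\rho^{-1}w\|_2\les\e\|\cR G\|_\infty.\]
Split the Fourier integral defining $\cR G$ at $|\xi+a|=\al^\delta$. Proposition~\ref{PROP:Q0} (ii) gives
\[\|\cR G\|_\infty\les(1+\delta|\log\al|)\|\ft G\|_\infty+\al^\delta\|\ft G'\|_\infty\le(C\delta\e^{-1}+C_\delta)\al,\]
with $C$ independent of $\delta$. Hence $\|\cB^\flat w\|_1=o(\al)$, and $f=G+\cB^\flat w$ satisfies $|\ft f(-a)|\sim\al$. The coefficients of $\cB^\flat$ are $\cO(1)$ and $\cR$ gains one derivative. By induction, $f=\cO(\al)$.

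We have $\ft{W_0}=i\ft{\chi_1}(\xi+a)/(\xi+a+i0)$. With $A=-i\ft f(-a)/p'(-a)$, it follows that $\ft{w_1}=\ft{f_1}/p$, where $f_1=\cO(\al)$ and $\ft{f_1}(-a)=0$. The only singularity of $\ft{w_1}$ is the cusp $|\xi|^\be$ at $0$, and the bounds on $w_1$ follow.

Since $(p+i0)^{-1}=\mathrm{p.v.}\,p^{-1}-i\pi\delta(p)$, Plancherel's identity gives
\[\jb{f,\Gamma w}=\tfrac12\ell_\Gamma p'(-a)|A|^2.\]
Pairing the equation for $w$ with $\Gamma Q_0$ and using \eqref{Gam} and \eqref{Pz}, we get $\|\cP w\|_2\les\al^{1.784-}$. The same bound then holds for $\|\cP w\|_1$. It also holds for $\|(\cV_{Q_0}-\cV_{Q^\flat})w\|_1$. This proves \eqref{flux}.
\end{proof}

From now on, we take
\begin{equation}\label{gamma}
\g=\ell\g_0,\qquad \tfrac12\le\ell\le2,\qquad \g_0=\frac{p'(-a)|A|^2}{(1-\be)M}.
\end{equation}
Thus $\g\sim\al^2/\e$ and $|A|^2\sim\e\g$. We write $Y=\g y$.

\begin{lemma}[Continuation of the wave]\label{LEM:W}
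There is $W\in\cH$, vanishing near $y=\be/\g$, such that
\begin{gather}
|W|\les\jb Y^{-\frac\be2},\qquad|\pa_yW|\les\jb Y^{-1-\frac\be2},\notag\\
|W-W_0|+|\pa_y(W-W_0)|\les\min(1,\g\jb y^2),\label{Wb}
\end{gather}
and
\[\cL(AW)-N(AW)=A\,p(D)W_0+E_1+E_2,\quad\|\rho E_1\|_{H^1}\les\al^{3-},\quad\|E_2\|_\cH\les\al^{4-}.\]
\end{lemma}

\begin{proof}
For $-\frac12\le\xi<0$, set
\[J=p'(\xi)-\frac{p(\xi)}\xi=\frac{\omega-(1-\be)|\xi|^\be}{|\xi|}\sim\frac1{|\xi|}.\]
Since $(p/\xi)'=J/\xi<0$, the equation $p(\xi)=Y\xi$ defines a function $\xi(Y)\in(-\frac12,0)$ for $Y\le Y_0$, with some fixed $Y_0\in(0,\be)$. It satisfies
\[\xi(0)=-a,\qquad\xi'=\xi/J,\qquad|\xi|\sim\jb Y^{-1},\qquad|\xi^{(n)}|\les\jb Y^{-1-n}.\]
Let $\phi(Y)=\int_0^Y\xi$, regard $J$ as a function of $Y$, and put
\[\mathcal T=-i\g\big(J\pa_Y+\tfrac12J'+\scr\big).\]
The transport equation $\mathcal Tb=|A|^2|b|^2b$, $b(0)=1$, is solved by
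\[|b|^2=\frac{J(0)}J\Big(\frac a{|\xi|}\Big)^{1-\be},\qquad(\arg b)'=\frac{|A|^2}\g\,\frac{|b|^2}J.\]
Hence $|b^{(n)}|\les\jb Y^{-\be/2-n}$. Let $\zeta$ be a smooth cutoff equal to $1$ for $Y\le Y_0/2$ and to $0$ for $Y\ge Y_0$. Define
\[\cU=\zeta(Y)b(Y)e^{i\phi(Y)/\g},\qquad W=\chi\,\cU.\]
The pointwise bounds are immediate.

Decompose $\zeta=\sum_{j\ge0}\zeta_j$, where $\zeta_0$ is supported in $[-2,Y_0]$ and equals $\zeta$ for $Y\ge-1$, and the other $\zeta_j$ are dyadic cutoffs to $-Y\sim2^j$. Let $\cU_j=\zeta_jbe^{i\phi/\g}$. Then $\|\cU_j\|_{\dot H^s}\les\g^{-1/2}2^{j(\scr-s)}$ for $0\le s\le1$, and so $W\in\cH$.

We use the following stationary phase expansion \cite[Section 7.7]{Ho}. Suppose that $g$ is bounded in $C^\infty$ with support in a fixed compact set, near which $\varphi'$ is bounded in $C^\infty$ and $\varphi'\le-c$. Then, for $\Omega(\xi)=|\xi|^\be$,
\[\Omega(\g D_x)(ge^{i\varphi/\g})=e^{i\varphi/\g}\Big[\Omega(\varphi')g-i\g\big(\Omega'(\varphi')g'+\tfrac12\Omega''(\varphi')\varphi''g\big)\Big]+\g^2e,\]
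with $\|e\|_2+\|\g e'\|_2\les1$. The singularity of $\Omega$ plays no role, because the Fourier transform of $ge^{i\varphi/\g}$ is $O(\g^\infty)$ away from the range of $\varphi'/\g$.

Apply this in the variable $x=2^{-j}Y$. Using $p(\xi)=Y\xi$ and $J'=p''(\xi)\xi'-1$, we obtain
\[\cL\,\cU_j=e^{i\phi/\g}\mathcal T(\zeta_jb)+e_j,\qquad\|e_j\|_{\dot H^s}\les\g^{3/2}2^{j(\scr-\be-s)},\quad0\le s\le1.\]
Now $\chi=1+O(\jb y^{-\infty})$ for $y<0$, and $\chi=O(\jb y^{-\infty})$ for $y>0$. Summing in $j$, we find
\[\cL W=|A|^2\chi N(\cU)+[p(D),\chi]\,\cU_0+i\g y\chi'\,\cU_0+O_\cH(\g^{3/2}).\]

Up to $O(\g^\infty)$, both $\cU_0$ and $\chi\,\cU_0$ have frequencies in a fixed compact subset of $(-\infty,0)$. In the commutator, we may therefore replace $p$ by a symbol $\tilde p\in C_c^\infty$. The operator $[\tilde p(D),\chi]$ has a Schwartz kernel and maps $e^{-iay}$ to $p(D)W_0$. Since $|\cU_0-e^{-iay}|\les\g\jb y^2$, the commutator term equals $p(D)W_0+\cO(\al^2)$, up to $O_\cH(\g^\infty)$. Finally, $i\g y\chi'\cU_0$ and $|A|^2(\chi-\chi^3)N(\cU)$ are $\cO(\al^2)$. Multiplying by $A$ proves the lemma.
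\end{proof}

\section{The linearized operator}\label{S4}

In this section, we invert $\cL-\cB$. The norms must distinguish the solitary wave from the much longer radiation zone. Set $\|r\|_{\rm loc}=\|\rho^{-1}r\|_{H^1}$ and
\begin{align*}
\|r\|_*&=\|r\|_\cH+\sup_{R\ge1}R^{-\sigma}\|r\|_{L^2(|Y|\le R)},\\
\|r\|_\cX&=\e^{\frac12}\|r\|_{\rm loc}+\g^{\frac12}\|r\|_*+\g^{\frac38}\|r\|_\infty,\\
\|f\|_\cY&=\inf_{f=f_1+f_2}\big(\e^{-2}\|\rho f_1\|_{H^1}+\g^{-\frac12}\|f_2\|_\cH\big).
\end{align*}
For fixed parameters, these three norms are equivalent to that of $\cH$.

\begin{proposition}\label{PROP:lin}
For $f\in\cH$, the equation $(\cL-\cB)r=f$ has a unique solution $r\in\cH$, and $\|r\|_\cX\les\|f\|_\cY$.
\end{proposition}

\begin{proof}
By \eqref{ssv}, $e^{i\tau\cL}$ is the free flow of \eqref{NLS} composed with a dilation and a translation. Hence
\begin{equation}\label{decay}
\|e^{i\tau\cL}f\|_{\dot H^s}=e^{-\g(s-\scr)\tau}\|f\|_{\dot H^s}.
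\end{equation}
In particular, $\cL$ is invertible on $\cH$. Its domain is $\{r\in\cH:\cL r\in\cH\}$, because nonzero solutions of $\cL r=0$ satisfy $|\ft r|=c_\pm|\xi|^{\be/2-1}$ and are not in $\cH$.

Let $r$ be a solution with $f=f_1+f_2$, and let $F_1=\cB r+f_1$. Put
\[L=\e^{\frac12}\|r\|_{\rm loc},\qquad H=\g^{\frac12}\|r\|_\cH,\qquad n=\e^{-2}\|\rho f_1\|_{H^1}+\g^{-\frac12}\|f_2\|_\cH.\]
By \eqref{B},
\begin{equation}\label{I}
I:=\|\rho F_1\|_{H^1}\|r\|_{\rm loc}+\|f_2\|_\cH\|r\|_\cH\les\e L^2+n(L+H).
\end{equation}

{\it Step 1: the global estimate.} By \eqref{decay}, $\operatorname{Im}(\cL r,r)_{\dot H^s}=\g(s-\scr)\|r\|_{\dot H^s}^2$ for $s=\sigma,1$. Since $\frac12<2\sigma<1$, differentiating the symbol gives $\|\rho|D|^{2\sigma}F_1\|_2\les\|\rho F_1\|_{H^1}$. Therefore $H^2\les I$.

\smallskip
{\it Step 2: the resonant frequencies.} Let $r_0=\chi_0(D)r$ and $\Phi=\arctan(\e y)$. Choose $\tilde p$ equal to $p$ on the support of $\chi_0$, with $\tilde p'\ge c>0$ and $\tilde p-\xi\in C_c^\infty$. We have
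\[|\Phi(y')-\Phi(y)-\e(y'-y)\rho(y)^{-1}\rho(y')^{-1}|\les\e^2\jb{y-y'}^C\rho(y)^{-1}\rho(y')^{-1}.\]
By Schur's test,
\[i[\tilde p(D),\Phi]=\e\rho^{-1}\big(\tilde p'(D)+O_{L^2\to L^2}(\e)\big)\rho^{-1}.\]
Moreover $|\jb{\Lambda r_0,\Phi r_0}|\les\|r_0\|_2^2$, as $y\Phi'$ is bounded. Now compute $\operatorname{Im}\int\Phi\,\bar r_0\,\cL r_0$ from the equation
\[\cL r_0=\chi_0(D)(F_1+f_2)-i\g(\xi\chi_0')(D)r.\]
This gives $\e\|\rho^{-1}r_0\|_2^2\les I+H^2$.

\smallskip
{\it Step 3: the other frequencies.} We have
\begin{equation}\label{ell}
r-m(D)\cB r=r_0+m(D)f-i\g\,m(D)\Lambda r.
\end{equation}
Here $|m|\les\e^{-2}\jb\xi^{-1}$ and $m(D)\Lambda=\Lambda m(D)+(\xi m')(D)$. With Hardy's inequality, these give
\[\|m(D)f\|_{\rm loc}\les n,\qquad\|m(D)\Lambda r\|_{\rm loc}\les\e^{-C}\|r\|_\cH.\]
Also $\|m(D)\cB r\|_{\rm loc}\les\|\rho^{-1}r\|_2$, and $\|r_0\|_{\rm loc}\les\|\rho^{-1}r_0\|_2$. Lemma~\ref{LEM:inv} now yields
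\[L\les\e^{\frac12}\|\rho^{-1}r_0\|_2+n+\e^{-C}\g^{\frac12}H.\]
Together with \eqref{I} and Steps 1 and 2, we obtain $L+H\les n$. It follows that $\|\cL r\|_\cH\les n$.

\smallskip
{\it Step 4: the remaining norms.} Let $R\ge1$, and let $\chi_R$ be a smooth cutoff to $|\xi|\le(10R)^{-1}$. Then $\|(1-\chi_R(D))r\|_2\les R^\sigma\|r\|_\cH$. With $m_R=\chi_R/p$, we have
\[\chi_R(D)r=m_R(D)\cL r-i\g\Lambda m_R(D)r-i\g(\xi m_R')(D)r.\]
On $|y|\le R/\g$, the term $\g y\pa_ym_R(D)r$ has $L^2$-norm $\les R^\sigma\|r\|_\cH$. Hardy's inequality bounds the others by $(R/\g)^\sigma(n+\g\|r\|_\cH)$. As $\sigma<\frac12$, we get $\g^{1/2}\|r\|_*\les n$.

For Littlewood--Paley pieces $f_j$ at frequency $2^j$, the Strichartz estimate
\[\|e^{-it|D|^\be}f_j\|_{L^4_tL^\infty_x}\les2^{j(2-\be)/4}\|f_j\|_2\]
holds; see \cite{COX}. Summing in $j$ gives $\|e^{i\tau\cL}f\|_{L^4([0,1/\g];L^\infty)}\les\|f\|_\cH$. Average the identity
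\[r=e^{i\tau\cL}r-i\int_0^\tau e^{i\tau'\cL}\cL r\,d\tau'\]
over $0\le\tau\le\g^{-1/2}$. We obtain
\[\|r\|_\infty\les\g^{\frac18}\|r\|_\cH+\g^{-\frac38}\|\cL r\|_\cH\les\g^{-\frac38}n.\]
This proves the estimate and uniqueness.

\smallskip
{\it Step 5: existence.} For $0\le\theta\le1$, repeat Steps 1--3 for $\cL-\theta\cB$, moving $m(D)\cB r$ to the right-hand side of \eqref{ell}. This gives
\[\|r\|_\cH\le C_{\e,\g}\big(\|(\cL-\theta\cB)r\|_\cH+\|\cB r\|_2\big).\]
Since $\cB:\cH\to L^2$ is compact, the operators $\cL-\theta\cB$ form a continuous family of semi-Fredholm operators. Their index is constant \cite[Theorem IV.5.17]{Ka}, and it is zero at $\theta=0$. So the injective operator $\cL-\cB$ is onto.
\end{proof}

\section{Construction of the self-similar profile}\label{S5}

In this section, we prove Theorem~\ref{THM} (i). We first solve \eqref{profile} up to a term of rank two, and then remove that term by choosing $\e$ and $\ell$.

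\begin{proposition}\label{PROP:mod}
Let $\tilde w=AW+w_1$. There is a unique $r$ with $\|r\|_\cX\le\g^{0.88}$ such that $Q=Q_0+\tilde w+r$ satisfies
\begin{equation}\label{mod}
\cL Q-N(Q)=\cP(Q-Q_0).
\end{equation}
In particular, $\|r\|_\infty\le\g^{0.505}$.
\end{proposition}

\begin{proof}
Let $Q_{\rm app}=Q_0+\tilde w$ and $N_2(z)=2Q_0|z|^2+\bar Q_0z^2$. By \eqref{Q0eq} and Lemmas~\ref{LEM:w} and \ref{LEM:W}, the error of $Q_{\rm app}$ in \eqref{mod} is
\begin{align*}
\cE={}&E_1+E_2+i\g\Lambda(Q_0+w_1)-(\cV_{Q_0}-\cV_{Q^\flat})\tilde w\\
&-\cB^\flat(\tilde w-w)-N_2(\tilde w)-\big(N(\tilde w)-N(AW)\big).
\end{align*}
Note that $\|\tilde w\|_{W^{1,\infty}}\les\al^{1-}$. In the norm $\|\rho\,\cdot\|_{H^1}$, the term $(\cV_{Q_0}-\cV_{Q^\flat})\tilde w$ is $\les\al^{1.784-}$. In the same norm, $E_1$, $\g\Lambda Q^\flat$, $\cB^\flat(\tilde w-w)$, and the part of $N_2$ containing $Q^\flat$ are $\les\al^{2-}$.

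The other terms are $E_2$, $\g\Lambda(Q^\sharp+w_1)$, the part of $N_2$ containing $Q^\sharp$, and cubic terms containing $w_1$. In $\cH$, they are $\les\al^{2.784-}$. Hence $\|\cE\|_\cY\le\g^{0.89}$.

It remains to solve
\[(\cL-\cB)r=-\cE+N(Q_{\rm app}+r)-N(Q_{\rm app})-\cV_{Q_0}r.\]
We first observe that
\begin{equation}\label{Wmult}
\|Wr\|_*+\|\bar Wr\|_*\les\|r\|_*.
\end{equation}
Indeed, split $W$ into dyadic pieces $W_R$ supported where $\jb Y\sim R$. For $s\in\{\sigma,1\}$, the difference-quotient form of the $\dot H^s$-norm and \eqref{Wb} give
\[\|W_Rr\|_{\dot H^s}\les R^{-\frac\be2}\big(\|r\|_{\dot H^s}+R^{-s}\|r\|_{L^2(|Y|\les R)}\big)\les R^{-\frac\be2}\|r\|_*,\]
and we sum in $R$.

Write $Q_{\rm app}=Q_1+AW$, where $Q_1=Q_0+w_1$ satisfies $|Q_1|+|Q_1'|\les\e\rho^{-1}$. By \eqref{Wmult}, the product estimate, and $|A|^2\sim\e\g$, we have, up to complex conjugation of the factors,
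\begin{align*}
\|(\cV_{Q_1}-\cV_{Q_0})r\|_\cY&\les\al^{1-}\|r\|_\cX,\\
\|Q_1AWr\|_\cY+\|(AW)^2r\|_\cY&\les\g^{-\frac12}\big(\e|A|\|r\|_{\rm loc}+|A|^2\|r\|_*\big)\les\e\|r\|_\cX,\\
\|Q_1r_1r_2\|_\cY+\|AWr_1r_2\|_\cY&\les\g^{-\frac78}\|r_1\|_\cX\|r_2\|_\cX,\\
\|r_1r_2r_3\|_\cY&\les\g^{-\frac74}\|r_1\|_\cX\|r_2\|_\cX\|r_3\|_\cX.
\end{align*}
Only the first line uses the weighted part of the $\cY$-norm. Since $\frac78<0.88<0.89$, Proposition~\ref{PROP:lin} gives a contraction on the ball of radius $\g^{0.88}$.
\end{proof}

\begin{proposition}[Balance of mass and momentum]\label{PROP:bal}
If $\be>\be_*$ is sufficiently close to $\be_*$, there are $\e$ and $\ell$ for which $\cP(Q-Q_0)=0$. The function $Q$ then solves \eqref{profile}.
\end{proposition}

\begin{proof}
Let $z=Q-Q_0$, so that $\|z\|_\infty\les\al^{1-}$. Equation \eqref{mod} reads
\[\cP z=-G+i\g\Lambda Q_0+(p(D)-\cV_{Q_0})z+i\g\Lambda z-N_2(z)-N(z).\]
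Pair it with $\Gamma Q_0$. We have $\jb{G,\Gamma Q_0}=0$, because $\ft G$ and $\ft{Q_0}$ are real. By the $L^1$-bounds in Proposition~\ref{PROP:Q0} (i), the terms $i\g\Lambda z$ and $N(z)$ contribute $O(\al^{3-})$. By \eqref{Gam}, the third term contributes $-\jb{z,\Gamma G}$.

In this term and in $\jb{N_2(z),\Gamma Q_0}$, we replace $z$ by $w$. Since
\[|z-w|\les\g^{0.505}+\al\min(1,\g\jb y^2),\]
the error is $O(\g^{1.004})$. The invariance of $\int|u|^4$ under phase rotations and translations gives
\[\jb{N_2(w),\Gamma Q_0}=-\jb{\cV_{Q_0}w,\Gamma w}.\]
Therefore
\[\jb{\cP z,\Gamma Q_0}=\g\jb{i\Lambda Q_0,\Gamma Q_0}+\jb{G+\cV_{Q_0}w,\Gamma w}+O(\g^{1.004}).\]
Now $\jb{i\Lambda Q_0,iQ_0}=-\frac{1-\be}2M$ and $\jb{i\Lambda Q_0,\pa_yQ_0}=\frac\be2P$. By \eqref{flux} and \eqref{gamma},
\begin{align*}
F_1&:=\jb{\cP z,iQ_0}=\tfrac{1-\be}2M\g_0(1-\ell)+O(\g^{1.004}),\\
F_2&:=\jb{\cP z,(\pa_y+ia)Q_0}=\tfrac\g2\big(\be P-(1-\be)aM\big)+O(\g^{1.004}).
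\end{align*}
The main term of $F_2$ is the balance \eqref{balance}.

Let $a_0$ be the value of $a$ at $\e=0$. Differentiating $p(-a)=0$ gives
\[\frac{\pa\log a}{\pa(\e^2)}=\frac{1-\be}{2(a+a^\be)}.\]
At $(\e,\be)=(0,\be_*)$, we have $a+a^\be=1$. With Proposition~\ref{PROP:Q0} (iii), we obtain, as $(\e,\be)\to(0,\be_*)$,
\[\log\frac{(1-\be)aM}{\be P}=-d_\be+\Big(\frac{1-2\be_*}6+o(1)\Big)\e^2,\qquad d_\be=\log\frac\be{(1-\be)a_0}.\]
When $\e=0$,
\[(1-\be)\,p\big(-\tfrac\be{1-\be}\big)=1-2\be-\be^\be(1-\be)^{1-\be},\]
which is negative for $\be>\be_*$. Since $p$ increases on $(-\infty,0)$, we get $d_\be>0$. Also $d_\be\to0$ as $\be\downarrow\be_*$.

Define $\e_\be>0$ by $\e_\be^2=6d_\be/(1-2\be_*)$, and consider the rectangle
\[\tfrac12\e_\be\le\e\le2\e_\be,\qquad\tfrac12\le\ell\le2.\]
As $\g$ is exponentially small in $1/\e$, the function $F_1$ has opposite signs on the sides $\ell=\frac12$ and $\ell=2$. Likewise, $F_2$ has opposite signs on the other two sides.

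Both functions are continuous. Indeed, along a convergent sequence of parameters, $w$ and $r$ are bounded in $\rho L^2$ and $\cH$. Their weak limits solve the limiting equations with the same bounds, so they are identified by uniqueness. The Poincar\'e--Miranda theorem gives a common zero of $F_1$ and $F_2$, and \eqref{Pz} concludes the proof.
\end{proof}

We now fix $\be$, $\e$, and $\g$ as in Proposition~\ref{PROP:bal}, and let constants depend on them. Note that $Q\not\equiv0$, since $|Q(0)|\sim\e$. The following lemma completes the proof of Theorem~\ref{THM} (i).

\begin{lemma}[Regularity of the profile]\label{LEM:smooth}
We have $Q\in\cH^n$ for every $n$, and $|Q(y)|\les\jb y^{-1/14}$.
\end{lemma}

\begin{proof}
Write \eqref{profile} as
\begin{equation}\label{ode}
(\be-\g y)DQ=|D|^\be Q-\big(\omega+\tfrac{i\be\g}2\big)Q+N(Q).
\end{equation}
This equation degenerates only at $y_*=\be/\g$. There $W=0$, $|Q_0|+|w_1|\le C\g$, and $|r|\le\g^{0.505}$, with $C$ uniform. So we can choose $\zeta\in C_c^\infty$, with $0\le\zeta\le1$ and $\zeta=1$ near $y_*$, such that $3|Q|^2\le\g/8$ on its support.

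Suppose that $Q'\in H^{s-1}$ for some $s\ge1$, and let $s'=s-\frac12$. By \eqref{ode} and $\be<\frac12$, we have $(1-\zeta)Q'\in H^{s'}$. Differentiating \eqref{profile} gives
\[Q'-(\cL+i\g)^{-1}\zeta\cV_QQ'=(\cL+i\g)^{-1}\cV_Q\big((1-\zeta)Q'\big).\]
By \eqref{decay}, $(\cL+i\g)^{-1}$ has norm at most $2/\g$ on $L^2$ and on $\dot H^{s'}$. So the right-hand side is in $H^{s'}$. Approximating the coefficients of $\zeta\cV_Q$ in $H^s$ by smooth functions, we get
\[\|\zeta\cV_Qh\|_2\le\tfrac\g8\|h\|_2,\qquad\|\zeta\cV_Qh\|_{\dot H^{s'}}\le\tfrac\g6\|h\|_{\dot H^{s'}}+C\|h\|_2.\]
Thus $(\cL+i\g)^{-1}\zeta\cV_Q$ is a contraction on $L^2$. It is also a contraction on $H^{s'}$ for the norm $\|h\|_{\dot H^{s'}}+K\|h\|_2$, with $K$ large. The Neumann series shows that $Q'\in H^{s'}$. By induction, $Q\in\cH^n$ for all $n$.

For large $R$, Hardy's inequality and \eqref{ode} give
\[\|Q\|_{L^2(|y|\sim R)}+R\|Q'\|_{L^2(|y|\sim R)}\les R^\sigma.\]
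Hence $|Q(y)|\les\jb y^{\sigma-1/2}$.
\end{proof}

\section{Blowup from smooth data}\label{S6}

In this section, we prove Theorem~\ref{THM} (ii) and (iii). Set $c_0=\g(\sigma-\scr)$, and fix an integer $n$ with $\g(n-\sigma)\ge3\|Q\|_\infty^2$. We equip $\cH^n$ with its Hilbert norm.

\begin{lemma}[Finitely many unstable directions]\label{LEM:LP}
There are $\delta\in(0,c_0)$ and a finite-dimensional real subspace $E\subset C_c^\infty(\R)$ with the following property. Let $V_0\in\cH^n$ and $F\in C([0,\infty);\cH^n)$ with $\|F(\tau)\|_{\cH^n}\les e^{-\delta\tau}$. Then there is $e\in E$, depending linearly on $(V_0,F)$, such that the solution of
\[i\pa_\tau V+(\cL-\cV_Q)V=F,\qquad V(0)=V_0+e,\]
satisfies
\[\sup_{\tau\ge0}e^{\delta\tau}\|V(\tau)\|_{\cH^n}\les\|V_0\|_{\cH^n}+\sup_{\tau\ge0}e^{\delta\tau}\|F(\tau)\|_{\cH^n}.\]
\end{lemma}

\begin{proof}
Let $\mathcal S(\tau)$ be the semigroup of the homogeneous equation on $\cH^n$. The operator
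\[KV=\big(|D|^\sigma\cV_QV,\ [\pa_y^n,\cV_Q]V\big)\]
is compact from $\cH^n$ to $L^2\times L^2$. To see this, approximate $Q$ in $\cH^n$ by test functions and use Rellich's theorem. By \eqref{decay} and the choice of $n$, homogeneous solutions satisfy
\[\tfrac12\tfrac d{d\tau}\|V\|_{\cH^n}^2\le-c_0\|V\|_{\cH^n}^2+\|KV\|_2\|V\|_{\cH^n}.\]
Hence
\[\|\mathcal S(1)V_0\|_{\cH^n}^2\le e^{-c_0}\|V_0\|_{\cH^n}^2+C\int_0^1\|K\mathcal S(\tau)V_0\|_2^2\,d\tau.\]
The last term tends to zero along weakly null sequences. So the essential spectral radius of $\mathcal S(1)$ is at most $e^{-c_0/2}$; see \cite[Section V.3]{EN} for such semigroups.

Choose $\delta\in(0,c_0/2)$ such that the circle $|z|=e^{-\delta}$ avoids the spectrum. The spectral projection $\Pi_u$ for the exterior of this circle has finite rank. By density, there is $E\subset C_c^\infty$ which $\Pi_u$ maps bijectively onto its range. Define $e$ by
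\[\Pi_u(V_0+e)=i\int_0^\infty\mathcal S(-\tau)\Pi_uF(\tau)\,d\tau.\]
Duhamel's formula on the two spectral subspaces gives the estimate.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{THM} {\rm(ii)}]
Choose $\tilde Q\in C_c^\infty$ close to $Q$ in $\cH^n$. Apply Lemma~\ref{LEM:LP} with
\[V_0=\tilde Q-Q,\qquad F=N(Q+V)-N(Q)-\cV_QV.\]
Since $\cH^n$ is an algebra, the contraction principle gives a solution $U=Q+V$ of $i\pa_\tau U+\cL U=N(U)$ such that
\[U(0)=\tilde Q+e\in C_c^\infty,\qquad\|V(\tau)\|_{\cH^n}\les e^{-\delta\tau}.\]
By \eqref{ssv}, $U$ defines a solution of \eqref{NLS} on $[0,T)$, with $T=1/(\be\g)$. By uniqueness in $\cH^n$ and persistence of regularity, it is the $H^\infty$-solution with this datum. The asymptotics follow from $\|V(\tau)\|_\infty\to0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{THM} {\rm(iii)}]
Let $\Per f=\sum_jf(\cdot+2\pi j)$. Take $\eta_0,\eta_1\in C_c^\infty((-\pi,\pi))$, with $\eta_0=1$ near $0$ and $\eta_1=1$ on the support of $\eta_0$. The function $u=\Per(\eta_1v)+h$ solves \eqref{NLS} on $\T$ provided that
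\begin{align}
i\pa_tv-|D|^\be v&=N(v)+\eta_0\big(N(v+h)-N(v)\big)&&\text{on }\R,\label{v}\\
i\pa_th-|D|^\be h&=\Per\big([|D|^\be,\eta_1]v\big)+\mathcal F&&\text{on }\T,\label{h}
\end{align}
where, on $[-\pi,\pi]$,
\[\mathcal F=N(\eta_1v+h)-\eta_1N(v)-\eta_0\big(N(v+h)-N(v)\big).\]
We start at a large self-similar time $\tau_0$, with $h=0$, and write $v$ in the form \eqref{ssv} with $U=Q+V$. We measure periodic functions in the norm
\[\|h\|_\ld=\ld^{\sigma-\scr}\|h\|_{H^\sigma(\T)}+\ld^{n-\scr}\|h\|_{H^n(\T)}.\]
It controls $\ld^{\be/2}\|h\|_\infty$. By Hardy's inequality, multiplication by a fixed cutoff is bounded in both directions between this norm and the $\cH^n$-norm in self-similar variables, uniformly for $\ld\le1$.

Let $\mathsf n=\|V\|_{\cH^n}+\|h\|_\ld\le1$. Each monomial in $\mathcal F$ has a smooth coefficient vanishing near $x=0$. Away from $x=0$, Lemma~\ref{LEM:smooth} gives $\ld^{\be/2}|v|\les\ld^{1/14}+\mathsf n$. By the product estimate,
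\[\ld^\be\|\mathcal F\|_\ld\les(\ld^{1/14}+\mathsf n)^2,\]
with Lipschitz constant $\les\ld^{1/14}+\mathsf n$ in $(V,h)$.

For $s\in\{\sigma,n\}$, the commutator term in \eqref{h} is bounded in $H^s(\T)$ by $C(\|v\|_{\dot H^\sigma}+\|v\|_{\dot H^s})$. Indeed, the high-frequency part of $|D|^\be$ gives a commutator of negative order whose kernel decays rapidly in both variables. The low-frequency part commutes with $\Per$ and is bounded by Hardy's inequality.

The free flow preserves $H^s(\T)$, and $dt=\ld^\be d\tau$. So Duhamel's formula for \eqref{h} yields
\[\|h(\tau)\|_\ld\les\int_{\tau_0}^\tau e^{-c_0(\tau-\tau')}\big(\ld^\be+(\ld^{1/14}+\mathsf n)^2\big)(\tau')\,d\tau'.\]
The last term of \eqref{v} contributes to the equation for $V$ a forcing of size $O(\|h\|_\ld)$ in $\cH^n$. Its Lipschitz constant is $O(1)$ in $h$ and $O(\mathsf n)$ in $V$. We solve for $V$ by Lemma~\ref{LEM:LP}, with $V_0=0$.

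Since $\delta<c_0<\g/14$, we obtain a contraction on a small ball for the norm
\[\sup_{\tau\ge\tau_0}e^{\delta(\tau-\tau_0)}\big(\|V\|_{\cH^n}+K\|h\|_\ld\big),\]
if we choose $K$ large, then the radius small, and then $\tau_0$ large. The initial datum of $u$ is smooth, because $U(\tau_0)\in Q+E$. So $u$ stays smooth until the finite time $T$ at which $\ld=0$. Finally, $\ld^{\be/2}\|u(t)\|_\infty\to\|Q\|_\infty$ as $t\uparrow T$.
\end{proof}

\end{document}
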